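\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\sT}{\mathsf T}
\newcommand{\D}{\mathsf D}
\newcommand{\M}{\mathsf M}
\newcommand{\one}{\mathbf 1}
\newcommand{\cost}{\operatorname{cost}}
\newcommand{\dist}{\operatorname{dist}}

\title{Exact quantum query complexity of random Boolean functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A quantum query algorithm is exact if it never errs. We prove that almost every Boolean function of $n$ variables can be computed exactly with $n/2+o(n)$ queries. This matches the lower bound $n/2$ given by the polynomial method. To our knowledge, the best previous upper bound for a typical function was $n-1$.

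The upper bound is universal: it holds for every random function whose values are unbiased and $n^6$-wise independent. The proof builds an approximate solution of a semidefinite program by an iteration that follows a deterministic state evolution, and then corrects it to an exact solution.
\end{abstract}

\section{Introduction and main results}

Let $f:\{0,1\}^n\to\{-1,1\}$ be a Boolean function, and let $Q_E(f)$ be the least number of queries to the bits of $x$ with which a quantum algorithm can output $f(x)$ with probability one, for every $x$. We study $Q_E(f)$ when $f$ is drawn at random.

The analogous question is settled for algorithms with bounded error. Van Dam \cite{vD} showed that $n/2+O(\sqrt n)$ queries suffice for every function, because they suffice to guess all of $x$. Ambainis \cite{A99} proved a lower bound of about $n/4$ for almost all functions, and Ambainis, Ba\v ckurs, Smotrovs and de Wolf \cite{ABSW} raised it to $n/2-o(n)$.

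Exact algorithms are much less well understood; see \cite{A18,MJM} for background. No analogue of van Dam's theorem is possible, since the AND function needs $n$ queries \cite{BBCMW}. Ambainis, Gruska and Zheng \cite{AGZ} proved that, up to negations, every other function needs at most $n-1$. In the opposite direction, $Q_E(f)\ge\deg(f)/2$ \cite{BBCMW}, where $\deg(f)$ is the degree of $f$ as a real multilinear polynomial. These results place the complexity of a typical function between $n/2$ and $n-1$. We know of no earlier upper bound of the form $(1-c)n$.

\subsection{The complexity of almost all functions}

Our main result is that the lower bound is asymptotically correct.

\begin{theorem}\label{thm:main}
Fix $\varepsilon>0$, and let $f$ be uniformly distributed over the Boolean functions of $n$ variables. With probability tending to one as $n\to\infty$,
\[
\frac n2\le Q_E(f)\le\Big(\frac12+\varepsilon\Big)n .
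\]
\end{theorem}

The closest recent results concern polynomials rather than algorithms. Anthony \cite{An} proved that almost every function has threshold degree $\lfloor n/2\rfloor$ or $\lceil n/2\rceil$. Rajagopalan and Saurabh \cite{RS} proved that almost every function has nondeterministic degree and rational degree at most $n/2+O(\sqrt{n\log n})$. The last two quantities are lower bounds on $Q_E$ \cite{dW}. They correspond to procedures that may abort, and so do not yield exact algorithms.

We do not determine the second-order term in Theorem \ref{thm:main}, and we make no claim about the number of gates between queries.

\subsection{Universality and state evolution}

The upper bound uses only low moments of the truth table.

\begin{theorem}\label{thm:univ}
Fix $\varepsilon>0$. Let $f$ be a random Boolean function whose values at any $n^6$ distinct points are independent uniform signs. If $n$ is large enough, then $Q_E(f)\le(1/2+\varepsilon)n$ with probability at least $1-e^{-n}$.
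\end{theorem}

Our reduction to a deterministic problem draws on the work of Bayati, Lelarge and Montanari \cite{BLM} on polytope phase transitions. They obtain an approximate certificate for a random convex program from an iteration that is polynomial in the disorder. A moment computation shows that the iteration follows a deterministic recursion, called state evolution, which is insensitive to the law of the disorder. A bound on least singular values then turns the approximate certificate into an exact statement.

Our proof has a similar outline, but for the semidefinite program of Barnum, Saks and Szegedy \cite{BSS}. Here the iterates are matrices, quadratic in $f$ up to small errors. State evolution tracks two functions on the cube, the spectrum of the quantum state and the spectrum of its product with $f$. No theorem of \cite{BLM} is invoked.

\subsection{Outline of the paper}

Section \ref{sec:sketch} reformulates the problem and explains the construction. Section \ref{sec:not} fixes notation and states the only probabilistic estimate on $f$ that we need. Section \ref{sec:proof} deduces the theorems from two propositions. The first constructs an approximate algorithm and is proved in Section \ref{sec:SE}. The second removes the errors and is proved in Section \ref{sec:exact}. Two computations are deferred to the appendices.

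\section{Exact algorithms: Sketch of main ideas}\label{sec:sketch}

Let $G=\mathbb F_2^n$ and $N=2^n$. We identify elements of $G$ with subsets of $\{1,\dots,n\}$, write $B+i$ for $B+\{i\}$, and set $B+0=B$. Let $X_i$ be the permutation matrix $(X_iv)(B)=v(B+i)$, so that $X_0=I$. With $\chi_B(x)=(-1)^{\sum_{i\in B}x_i}$, define
\[
g(B)=N^{-1/2}\sum_xf(x)\chi_B(x),\qquad g_A(B)=g(A+B),\qquad Z(A,B)=N^{-1/2}g(A+B).
\]
The matrix $Z$ is multiplication by $f$, written in the Fourier basis. It is symmetric and orthogonal, and commutes with each $X_i$.

A query maps $|i,z\rangle$ to $(-1)^{x_i}|i,z\rangle$, where $0\le i\le n$ and $x_0=0$. Expand the state of an algorithm on input $x$ as $\psi_x=\sum_B\chi_B(x)\widehat\psi_B$. Its \emph{Gram matrix} is $M(B,B')=\langle\widehat\psi_B,\widehat\psi_{B'}\rangle$. We write $M\to M'$ if
\[
M=\sum_{i=0}^nF_i,\qquad M'=\sum_{i=0}^nX_iF_iX_i\qquad\text{for some }F_0,\dots,F_n\succeq0 .
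\]
This relation is preserved by nonnegative linear combinations, and $M\to M$ for every $M\succeq0$.

\begin{lemma}[\cite{BSS}]\label{lem:BSS}
Let $M$ be the Gram matrix of an algorithm after $q$ queries. If $M\to M'$, then $M'$ is the Gram matrix of an algorithm after $q+1$ queries. If $MZ=ZM$, then $Q_E(f)\le q$.
\end{lemma}

\begin{proof}
Choose vectors $(\phi_{B,i})_B$ with Gram matrix $F_i$. The map $\widehat\psi_B\mapsto\sum_i|i\rangle\otimes\phi_{B,i}$ is an isometry independent of $x$. A query then produces the coefficients $\sum_i|i\rangle\otimes\phi_{B+i,i}$, whose Gram matrix is $M'$. If $MZ=ZM$, then $\psi_x\perp\psi_y$ whenever $f(x)\ne f(y)$, so a measurement determines $f(x)$.
\end{proof}

Van Dam's algorithm keeps $M$ diagonal. It moves a probability distribution $\rho$ on $G$ outward by one level per query, until $M$ is close to $I/N$ in trace norm. The remaining error cannot be repaired at the end. Indeed, suppose an exact algorithm makes $q$ queries, and let $v$ be in the range of its Gram matrix at time $t$. Running the algorithm backward shows that $(Zv)(A)=0$ for $|A|>2q-t$. Thus, if $q\approx n/2$, then $ZMZ$ must vanish on a Hamming ball that grows at nearly unit speed throughout the computation.

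We therefore evolve a second function $w$, which vanishes on the growing ball and equals one away from it. The candidate Gram matrix is
\begin{equation}\label{eq:ansatz}
\operatorname{diag}(\rho)+\sum_A(w(A)-1)\,(\rho g_A)(\rho g_A)^{\sT},
\end{equation}
where products of vectors are entrywise. While the ball is smaller than the effective support of $\rho$, the relevant vectors $\sqrt\rho\,g_A$ are nearly orthonormal. The correction term in \eqref{eq:ansatz} then cancels the unwanted part of $ZMZ$.

One query advances $\rho$ and $w$ together, up to an error $o(1)$. A deterministic recursion makes this error nearly exponentially small. What is left is carried to the end of the computation along random walks that respect all the constraints, and is removed there by mixing. All these corrections are small, so they can be paid for with a small fraction of each query.

\section{Notations and basic estimates}\label{sec:not}

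Fix $\gamma\in(0,1/100)$ and let $n$ be large. Constants $C,c>0$ and the symbols $O,o$ may depend on $\gamma$ but on nothing else. For a function $\sigma$ on $G$, let $\D_\sigma$ be the corresponding diagonal matrix. A matrix is \emph{on} a subspace $W$ if it is symmetric and its range lies in $W$. A quantity is \emph{negligible} if it is at most $\exp(-cn^{0.9})$. Set $|A|_*=\min(|A|,n-|A|)$.

\subsection{The schedule}

Let $m=n/2-\lfloor(1/2-\gamma)n\rfloor$. Define $T$ and $\mu_0<\dots<\mu_T$ by
\[
\mu_T=n/2,\qquad\mu_{t-1}=\mu_t-e^{-4m/\mu_t},\qquad m-1<\mu_0\le m .
\]
The increments lie in $[e^{-4},e^{-8\gamma}]$. For an absolute constant $C_0$,
\begin{equation}\label{eq:T}
T\le\int_{m-1}^{n/2}e^{4m/s}\,ds\le\big(\tfrac12+C_0\gamma\log(1/\gamma)\big)n .
\end{equation}
Put $\tau_t=\mu_t/n$ and $a_t=\lceil\mu_t-m\rceil$. Then $a_0=0$, the increments of $a_t$ are $0$ or $1$, and a zero increment occurs at least once in every $C$ steps.

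Let $h_t$ be the sequence with $h_T=2m$ that increases by one at every $\lceil2T/m\rceil$th zero increment of $a_t$ and is otherwise constant. Thus $3m/2\le h_t\le2m$, and $h_t$ increases at least once in every $C$ steps. Set
\[
b_t=a_t+h_t,\qquad\Lambda_t=\{B:a_t\le|B|\le b_t\}.
\]
The increments of $b_t$ are $0$ or $1$. Also $m/2\le b_t-\mu_t\le m+1$ and $b_T=n-a_T$.

Let $\nu_t$ be the product Bernoulli$(\tau_t)$ distribution on $G$. Since $\gamma/2\le\tau_t\le1/2$, the numbers $\nu_t(B)$, $\nu_t(B+i)$ and $\nu_{t+1}(B)$ are within a factor $C$ of each other.

\begin{definition}[State evolution]
Let $\rho_t$ be the distribution, uniform on each level, under which $|B|$ is a $\mathrm{Bin}(n,\tau_t)$ variable rounded to the nearest point of $[a_t,b_t]$. Let
\[
w_t(A)=\begin{cases}0,&|A|_*<a_t,\\ \binom n{a_t}^{-1}\sum_{k\le a_t}\binom nk,&|A|_*=a_t,\\ 1,&|A|_*>a_t.\end{cases}
\]
\end{definition}

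The binomial tails involved decay geometrically. Hence $\nu_t\le\rho_t\le C\nu_t$ on $\Lambda_t$, and the nonzero values of $w_t$ lie in $[1,C]$. Note that $w_0\equiv1$ and $\rho_T=w_T/N$.

\subsection{Subspaces and flows}

Define
\[
W(a,b)=\big\{v\in\R^G:\ v(B)=0\text{ unless }a\le|B|\le b,\ \ \langle g_A,v\rangle=0\text{ if }|A|_*<a\big\}
\]
and $W_t=W(a_t,b_t)$. Every space $W(a,n-a)$ is invariant under $Z$. In particular $W_T$ is. We use the norms
\[
\|v\|_t=\|\D_{\nu_t}^{-1/2}v\|_2,\qquad\|\Delta\|_t=\|\D_{\nu_t}^{-1/2}\Delta\D_{\nu_t}^{-1/2}\|_{\rm op}.
\]
Let $P_t=\D_{\nu_t}^{1/2}\Pi\D_{\nu_t}^{1/2}$, where $\Pi$ is the orthogonal projection onto $\D_{\nu_t}^{-1/2}W_t$. If $\Delta$ is on $W_t$, then $\pm\Delta\preceq\|\Delta\|_tP_t$. Put $P_{-1}=P_0$ and $P_{T+1}=P_T$.

A \emph{flow} is a tuple $E=(E_1,\dots,E_n)$ of symmetric matrices. We write
\[
\partial E=\sum_{i=1}^n(X_iE_iX_i-E_i).
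\]
Let $\cost_t(E)$ be the infimum of the numbers $\eta$ for which there are matrices $Q_i\succeq\pm E_i$ with $\sum_i(Q_i+X_iQ_iX_i)\preceq\eta(P_t+P_{t+1})$. The cost is subadditive. Expressions like $\partial E$ appear in the adversary bound for state conversion \cite{LMRSS}, and our way of implementing them is close to the use of catalysts in \cite{BY}.

\begin{lemma}\label{lem:flow}
(a) Suppose each $E_i$ is on $W_t$, and each $X_iE_iX_i$ is on $W_t$ or on $W_{t+1}$. Then $\cost_t(E)\le C\sum_i\|E_i\|_t$.

(b) If $\cost_t(E)<\eta$ and $K\succeq2\eta(P_t+P_{t+1})$, then $K\to K+\partial E$.
\end{lemma}

\begin{proof}
For (a), take $Q_i=\D_{\nu_t}^{1/2}|\D_{\nu_t}^{-1/2}E_i\D_{\nu_t}^{-1/2}|\D_{\nu_t}^{1/2}$, which has the same range and norm as $E_i$. For (b), take $F_i=E_i+Q_i+X_iQ_iX_i\succeq0$ for $i\ge1$, and $F_0=K-\sum_{i\ge1}F_i\succeq0$.
\end{proof}

\subsection{The moment estimate}

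From now on, $f$ is as in Theorem \ref{thm:univ}.

\begin{lemma}\label{lem:gram}
Fix $A_1,\dots,A_K\in G$ and $u_1,\dots,u_K\in\R^G$, with $K\le N^2$ and $\|u_j\|_\infty^2\le\kappa$. Let $Y$ have columns $g_{A_j}u_j$, and let $\Sigma(j,l)=\one(A_j=A_l)\langle u_j,u_l\rangle$. With probability at least $1-e^{-n^5}$,
\[
\|Y^{\sT}Y-\Sigma\|_{\rm op}\le Cn^5\Big(\sqrt{K\kappa\|\Sigma\|_{\rm op}}+K\kappa\Big).
\]
\end{lemma}

The proof is in Appendix \ref{app:gram}. We apply this lemma to fewer than $e^{n^4}$ families, none of which depends on $f$. We work on the event that all the resulting bounds hold. It has probability at least $1-e^{-n}$.

Put $K_t=\lfloor e^{\gamma^2n}\binom n{a_t}\rfloor$ and $L=\exp(n^{0.95})$. By Hoeffding's inequality,
\[
\max_{B\in\Lambda_t}\nu_t(B)\le Ce^{-2\gamma^2n}\Big/\binom n{a_t}.
\]
Consequently the bound in Lemma \ref{lem:gram} is at most $e^{-cn}$ whenever
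\begin{equation}\label{eq:regular}
K\le K_t,\qquad\text{no }A\text{ occurs more than }L\text{ times},\qquad|u_j|\le L\sqrt{\nu_t}\,\one_{\Lambda_t}.
\end{equation}
In particular, fix $R\subseteq\Lambda_t$ and $S\subseteq G$ with $|S|\le K_t$, and take $u_j=\sqrt{\nu_t}\one_R$. We obtain two facts.
\begin{itemize}
\item[(I1)] If $v$ is supported on $R$, then $\sum_{A\in S}\langle g_A,v\rangle^2\le(\nu_t(R)+e^{-cn})\|v\|_t^2$.
\item[(I2)] Suppose $\nu_t(R)\ge1/2$. For every $z\in\R^S$ there is $v$ supported on $R$ with $\langle g_A,v\rangle=z_A$ for $A\in S$, and $\|v\|_t^2\le\|z\|_2^2/(\nu_t(R)-e^{-cn})$.
\end{itemize}
Finally, choose $\beta=\beta(\gamma)>0$ with $\sum_{k\le\beta n}\binom nk\le e^{\gamma^2n/2}$. Then
\begin{equation}\label{eq:ball}
\#\{A:|A|_*\le a_t+\beta n\}\le2(n+1)e^{\gamma^2n/2}\binom n{a_t}\le e^{-cn}K_t .
\end{equation}

\section{Proofs of Theorems \ref{thm:main} and \ref{thm:univ}}\label{sec:proof}

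The first proposition gives an approximate algorithm. The matrices $M_t^-$ and $M_t^+$ are its states on arrival at time $t$ and on departure.

\begin{proposition}\label{prop:SE}
For $0\le t\le T$ there are positive semidefinite matrices $M_t,M_t^-,M_t^+$ on $W_t$ such that:
\begin{itemize}
\item[(a)] $M_0^-=\D_{\rho_0}$, $M_t^+\to M_{t+1}^-$ for $t<T$, and $M_T^+$ commutes with $Z$;
\item[(b)] $M_t\succeq P_t/2$ and $\|M_t^\pm-M_t\|_t=o(1)$;
\item[(c)] $M_t^+-M_t^-=\partial E^t+R_t$, where $\cost_t(E^t)=o(1)$, $R_t$ is on $W_t$, and $\|R_t\|_t$ is negligible.
\end{itemize}
\end{proposition}

The second proposition disposes of an arbitrary error, at a price that negligible errors can afford.

\begin{proposition}\label{prop:exact}
Let $\Delta$ be on $W_t$. There are flows $E^t,\dots,E^T$ such that $\Delta_r=\Delta+\partial(E^t+\dots+E^{r-1})$ is on $W_r$ for $t\le r\le T$, and $\Delta_{T+1}$ commutes with $Z$. Moreover,
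\[
\|\Delta_r\|_r+\cost_r(E^r)\le\exp(Cn^{0.6})\|\Delta\|_t\qquad(t\le r\le T).
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:univ}]
Set $M_{-1}^\pm=M_0^-$, $M_{T+1}^\pm=M_T^+$ and $D_t=M_t^+-M_t^-$. Apply Proposition \ref{prop:exact} to each $-R_t$ and add the results. This gives matrices $\Omega_t$ and flows $\bar E^t$ with $\Omega_{-1}=\Omega_0=0$ and
\[
D_t+\Omega_{t+1}-\Omega_t=\partial\bar E^t,\qquad\cost_t(\bar E^t)=o(1),\qquad\pm\Omega_t\preceq o(1)P_t\qquad(-1\le t\le T).
\]
The matrix $\Omega_{T+1}$ commutes with $Z$.

Put $\bar M_t^\pm=(M_t^\pm+M_{t+1}^\pm)/2$ and $\Omega_t'=\Omega_t-D_t/2$. Then $\bar M_t^+\to\bar M_{t+1}^-$ for $t<T$, and
\begin{equation}\label{eq:balance}
\bar M_t^++\Omega_{t+1}'=\bar M_t^-+\Omega_t'+\partial\bar E^t .
\end{equation}
For $\alpha\in[0,1]$ define
\[
S_t(\alpha)=(1-\alpha)\bar M_{t-1}^++\alpha\bar M_t^-+\Omega_t',
\]
omitting terms with coefficient zero. We claim that
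\begin{equation}\label{eq:moves}
S_t(\alpha)\to S_{t+1}(\alpha')\quad\text{if }0\le\alpha'\le\alpha-\gamma,\qquad\qquad S_t(\alpha)\to S_t(1)\quad\text{if }\alpha\ge\gamma .
\end{equation}
For the first relation, let $K=\alpha\bar M_t^--\alpha'\bar M_t^++\Omega_t'$. Proposition \ref{prop:SE}(b) gives $K\succeq(\gamma/4-o(1))(P_t+P_{t+1})$, so $K\to K+\partial\bar E^t$ by Lemma \ref{lem:flow}(b). Therefore
\[
S_t(\alpha)=(1-\alpha)\bar M_{t-1}^++K+\alpha'\bar M_t^+\ \to\ (1-\alpha)\bar M_t^-+K+\partial\bar E^t+\alpha'\bar M_{t+1}^- .
\]
The right side equals $S_{t+1}(\alpha')$ by \eqref{eq:balance}. For the second relation, advance $(1-\alpha)\bar M_{t-1}^+$ and leave $\alpha\bar M_t^-+\Omega_t'\succeq0$ unchanged.

The state $\sum_B\sqrt{\rho_0(B)}\chi_B(x)|B\rangle$ can be prepared with $b_0\le2m$ queries. Its Gram matrix is $\D_{\rho_0}=S_{-1}(1)$. Now use \eqref{eq:moves} repeatedly. Decrease $\alpha$ by $\gamma$ at each step, reset it to $1$ whenever it falls below $1/2$, and take $\alpha'=0$ in the last step. We reach $S_{T+1}(0)=M_T^++\Omega_{T+1}$, which commutes with $Z$. By Lemma \ref{lem:BSS},
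\[
Q_E(f)\le2m+(1+2\gamma)(T+2)+1 .
\]
By \eqref{eq:T}, this is at most $(1/2+\varepsilon)n$ if $\gamma$ is small enough.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The upper bound is a case of Theorem \ref{thm:univ}. The top Fourier coefficient of $f$ is proportional to a sum of $N$ independent signs, so it vanishes with probability $O(N^{-1/2})$. When it does not vanish, $Q_E(f)\ge\deg(f)/2=n/2$ by \cite{BBCMW}.
\end{proof}

\section{State evolution: Proof of Proposition \ref{prop:SE}}\label{sec:SE}

\subsection{One step of the iteration}

We first describe how a query acts on the pair $(\rho_t,w_t)$.

\begin{definition}
A \emph{splitting at time $t$} is a deterministic collection $(\pi_i,\sigma^i,w^i)_{0\le i\le n}$. Here $\pi$ is a positive probability vector with $\pi_1=\dots=\pi_n$, the $\sigma^i$ are probability distributions on $G$, and the $w^i$ are nonnegative functions. We require:
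\begin{itemize}
\item[(1)] $\sum_i\pi_i\sigma^i=\rho_t$ and $\sum_i\pi_iw^i=w_t$.
\item[(2)] $\sigma^i\le C\nu_t$, $w^i\le C$, and $w^i(A)=1$ for $|A|_*>a_t+2$.
\item[(3)] For $i\ge1$, $w^i(A)$ depends on $i$ only through $\one(i\in A)$.
\item[(4)] There is $\varphi:\{0,1\}\to[0,C]$ with $\tau_t\varphi(1)+(1-\tau_t)\varphi(0)=1$ such that, uniformly for $\big||B|-\mu_t\big|\le10n/\log n$,
\[
\sigma^0(B)/\nu_t(B)=1+o(1),\qquad\sigma^i(B)/\nu_t(B)=\varphi(\one(i\in B))+o(1)\quad(i\ge1).
\]
\end{itemize}
\end{definition}

\begin{lemma}\label{lem:step}
For each $t<T$ there is a splitting at time $t$ such that $(\pi_i,X_i\sigma^i,X_iw^i)_i$ is a splitting at time $t+1$.
\end{lemma}

The proof is in Appendix \ref{app:step}.

Let $(\sigma,w)$ be $(\rho_t,w_t)$ or one of the pairs in a splitting at time $t$. Let $Y$ have columns $\sqrt\sigma g_A$, indexed by the sets $A$ with $w(A)\ne1$. Put $H=Y^{\sT}Y$. By \eqref{eq:regular} and \eqref{eq:ball}, $\|H-I\|_{\rm op}\le e^{-cn}$. Define
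\[
\M(\sigma,w)=\D_\sigma^{1/2}\Big(I-YH^{-1}Y^{\sT}+YH^{-1}\operatorname{diag}(w(A))H^{-1}Y^{\sT}\Big)\D_\sigma^{1/2}.
\]
This matrix is positive semidefinite, and it annihilates $g_A$ whenever $w(A)=0$. It satisfies
\begin{gather}
X_i\M(\sigma,w)X_i=\M(X_i\sigma,X_iw),\label{eq:cov}\\
\Big\|\M(\sigma,w)-\D_\sigma-\sum_A(w(A)-1)(\sigma g_A)(\sigma g_A)^{\sT}\Big\|_t\le e^{-cn}.\label{eq:dress}
\end{gather}

Set $M_t=\M(\rho_t,w_t)$. On $\R^{\Lambda_t}$, the middle factor in its definition has kernel spanned by the columns with $w_t(A)=0$. Its other eigenvalues are at least $1/2$. Thus $M_t$ has range $W_t$. Since $\rho_t\ge\nu_t$ on $\Lambda_t$, we also get $M_t\succeq P_t/2$.

\subsection{Reduction to a deterministic problem}

A deterministic family of matrices $\Theta=(\Theta(A))_{A\in G}$ is \emph{tame} if it has two properties. It vanishes for $|A|_*>a_t+\beta n$, and each $\Theta(A)$ is a sum of at most $L/2$ terms $\pm zz^{\sT}$ with $|z|\le L\nu_t\one_{\Lambda_t}$. Define
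\[
\Phi(\Theta)=\sum_A\D_{g_A}\Theta(A)\D_{g_A}.
\]
The dependence on $f$ is confined to $\Phi$, and we have the exact identity
\begin{equation}\label{eq:intertwine}
X_j\Phi(\Theta)X_j=\Phi\big((X_j\Theta(A+j)X_j)_A\big).
\end{equation}

\begin{lemma}\label{lem:transfer}
Let $\Theta$ be tame.

(a) We have $\|\Phi(\Theta)\|_t\le\max_A\|\Theta(A)\|_t+e^{-cn}$.

(b) Suppose the vectors $z$ are supported on a fixed set $R\subseteq\Lambda_t$ with $\nu_t(R)\ge1/2$. Suppose also that $\|\Theta(A)\one\|_t\le\zeta$ for all $A$ in a fixed set $S\subseteq\{|A|_*\le a_t\}$. Then $\Phi(\Theta)$ is within $C\zeta+e^{-cn}$, in the norm $\|\cdot\|_t$, of a matrix on
\[
\{v\in\R^R:\langle g_A,v\rangle=0\text{ for all }A\in S\}.
\]
\end{lemma}

\begin{proof}
Write $\D_{\nu_t}^{-1/2}\Phi(\Theta)\D_{\nu_t}^{-1/2}=YJY^{\sT}$, where $Y$ has columns $g_Az/\sqrt{\nu_t}$ and $J$ is a diagonal sign matrix. For (b), let $Y'$ have columns $g_A\sqrt{\nu_t}\one_R$, $A\in S$. All these columns together satisfy \eqref{eq:regular}.

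Replace each column $g_Au$ by $e_A\otimes u$, where $(e_A)$ is the standard basis. This changes the joint Gram matrix by at most $e^{-cn}$, and its square root by at most $e^{-cn/2}$. Both Gram matrices have norm $e^{o(n)}$. By polar decomposition, the norms of $YJY^{\sT}$ and $YJY^{\sT}Y'$ therefore change by exponentially small amounts. After the replacement these matrices are block diagonal, with norms $\max_A\|\Theta(A)\|_t$ and $\max_{A\in S}\|\Theta(A)\one\|_t$. This proves (a).

For (b), compress $YJY^{\sT}$ to the orthogonal complement of the columns of $Y'$, and use that the least singular value of $Y'$ is at least $1/2$.
\end{proof}

\subsection{Reducing the error}

\begin{lemma}\label{lem:push}
For a splitting at time $t$, let $M=\sum_i\pi_i\M(\sigma^i,w^i)$. Then $M$ is on $W_t$ and $\|M-M_t\|_t=o(1)$. Moreover $M-M_t=\partial E+\Delta$, where $\cost_t(E)=o(1)$, $\Delta$ is on $W_t$, and $\|\Delta\|_t$ is negligible.
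\end{lemma}

\begin{proof}
Write $\nu=\nu_t$ and $S=\{|A|_*<a_t\}$. By (1), each $\sigma^i$ is supported on $\Lambda_t$ and each $w^i$ vanishes on $S$. So $M$ is on $W_t$. By \eqref{eq:dress}, $M-M_t$ is exponentially close to $\Phi(\Theta)$, where
\[
\Theta(A)=\sum_i\pi_i(w^i(A)-1)\sigma^i(\sigma^i)^{\sT}-(w_t(A)-1)\rho_t\rho_t^{\sT}.
\]
For $A\in S$ we have $\Theta(A)\one=0$.

Obtain $\Theta_0(A)$ from $\Theta(A)$ by setting to zero the rows and columns $B$ with $\big||B|-\mu_t\big|>m/4$. The entries of $\Theta(A)$ are $O(\nu(B)\nu(B'))$. Bounding the operator norm by the Frobenius norm gives $\|\Theta(A)-\Theta_0(A)\|_t\le e^{-cn}$.

Call $j$ \emph{inward} for $A$ if $|A+j|_*<|A|_*$, and \emph{outward} otherwise. Let $k_0=\lceil n^{0.9}\rceil$. For $k<k_0$, distribute $\Theta_k(A)$ evenly among the outward neighbors of $A$. That is, define
\[
\Theta_{k+1}(A)=\sum_{j\text{ inward for }A}\frac{X_j\Theta_k(A+j)X_j}{n-|A|_*+1},\qquad
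\Xi_j(A)=\frac{\one(j\text{ outward for }A)}{n-|A|_*}\sum_{k<k_0}\Theta_k(A).
\]
These families are tame and vanish for $|A|_*>a_t+k_0+2$. Their rows are supported on $R=\{a_t<|B|<b_t\}$. By \eqref{eq:intertwine},
\begin{equation}\label{eq:tele}
\partial\big(\Phi(\Xi_1),\dots,\Phi(\Xi_n)\big)=\Phi(\Theta_{k_0})-\Phi(\Theta_0).
\end{equation}

We next show that $\Theta_k$ decays geometrically. Put
\[
\theta_k(A,B,B')=\frac{\Theta_k(A)(B,B')}{\nu(B)\nu(B')},\qquad r_j(B)=\frac{\nu(B+j)}{\nu(B)}.
\]
Then
\begin{equation}\label{eq:theta}
\theta_{k+1}(A,B,B')=\sum_{j\text{ inward for }A}\frac{r_j(B)r_j(B')}{n-|A|_*+1}\,\theta_k(A+j,B+j,B'+j).
\end{equation}
In particular $|\theta_k|\le C^{k+1}$ everywhere.

The sets $A,B,B'$ divide $\{1,\dots,n\}$ into eight cells. Call the triple \emph{$k$-typical} if each cell size is within $n/\log n+2(k_0-k)$ of its mean, where the mean is taken for fixed $A$ and independent $B,B'\sim\nu$. On $0$-typical triples, $\rho_t=\nu$ at $B$ and $B'$. Properties (3) and (4) then give
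\[
\theta_0(A,B,B')=\sum_i\pi_i(w^i(A)-1)\Big(\frac{\sigma^i(B)\sigma^i(B')}{\nu(B)\nu(B')}-1\Big)=o(1).
\]
If the triple on the left of \eqref{eq:theta} is $(k+1)$-typical, then the triples on the right are $k$-typical. The function $r_j$ is bounded, depends only on $\one(j\in B)$, and has mean one. For $|A|_*\le a_t+k_0+2$, the coefficients in \eqref{eq:theta} therefore sum to
\[
\frac{|A|_*+o(n)}{n-|A|_*+1}\le1-\gamma .
\]
Hence $|\theta_k|\le o(1)(1-\gamma)^k$ on $k$-typical triples. The squared Frobenius norm of $\D_\nu^{-1/2}\Theta_k(A)\D_\nu^{-1/2}$ is $\E_{B,B'}\theta_k^2$. Hoeffding's inequality now gives
\[
\max_A\|\Theta_k(A)\|_t\le o(1)(1-\gamma)^k+C^{k+1}e^{-cn/\log^2n}\qquad(k\le k_0).
\]
By Lemma \ref{lem:transfer}(a), $\|M-M_t\|_t=o(1)$ and $\|\Phi(\Xi_j)\|_t=o(1/n)$, while $\|\Phi(\Theta_{k_0})\|_t$ is negligible.

It remains to enforce the constraints. Inward neighbors of elements of $S$ lie in $S$, and $X_j\one=\one$. So $\|\Theta_k(A)\one\|_t\le C^ke^{-cn}$ for $A\in S$. If $A\notin S$ and $A+j\in S$, then $\Xi_j(A)=0$. Apply Lemma \ref{lem:transfer}(b) with the set $S\cup(S+j)$. It gives a matrix $E_j$, exponentially close to $-\Phi(\Xi_j)$, such that $E_j$ and $X_jE_jX_j$ are both on $W_t$. The lemma follows from \eqref{eq:tele} and Lemma \ref{lem:flow}(a).
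\end{proof}

\subsection{Proof of Proposition \ref{prop:SE}}

For $t<T$, take the splitting in Lemma \ref{lem:step} and set
\[
M_t^+=\sum_i\pi_i\M(\sigma^i,w^i),\qquad M_{t+1}^-=\sum_i\pi_iX_i\M(\sigma^i,w^i)X_i .
\]
Set also $M_0^-=M_0=\D_{\rho_0}$ and $M_T^+=(M_T+ZM_TZ)/2$. Then (a) holds. In view of \eqref{eq:cov} and Lemma \ref{lem:push}, parts (b) and (c) follow once we show that $\|M_T-ZM_TZ\|_T$ is negligible.

Here $\|\cdot\|_T=N\|\cdot\|_{\rm op}$. Let $V=\D_{w_T}-I$, which is supported on $S=\{|A|_*\le a_T\}$. Since $\rho_T=w_T/N$, equation \eqref{eq:dress} says that $NM_T$ is exponentially close to
\[
I+V+(I+V)ZVZ(I+V).
\]
We have $|S|\le e^{-cn}N$. Lemma \ref{lem:gram}, with $A_j$ ranging over $S$ and $u_j=N^{-1/2}\one_S$, shows that the $S\times S$ submatrix of $Z$ has exponentially small norm. The same is then true of $VZV$. So $NM_T$ is exponentially close to $I+V+ZVZ$, which commutes with $Z$. \qed

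\section{Exact correction: Proof of Proposition \ref{prop:exact}}\label{sec:exact}

Let $d=\lceil n^{0.6}\rceil$. We use two operations. A single step moves a matrix one level away from the advancing constraints, but loses a constant factor, so we can afford only $O(d)$ such steps. A long walk covers $\beta n$ units of time at polynomial loss, but must start at distance $d$ from the constraints. Both rest on the following lemma.

\begin{lemma}\label{lem:subspace}
Let $U_\omega$ be a random subspace of $W\subseteq\R^G$, taking finitely many values. Suppose $q<1/2$ and $\E_\omega\dist_t(v,U_\omega)^2\le q\|v\|_t^2$ for all $v\in W$. Then every $\Delta$ on $W$ can be written as $\E_\omega\Delta_\omega$, where $\Delta_\omega$ is on $U_\omega$ and
\[
\|\Delta_\omega\|_t\le\frac{\|\Delta\|_t}{(1-q)(1-2q)}.
\]
If $t=T$ and $q\le1/16$, then also $\E_\omega\|\Delta_\omega-\Delta\|_F\le8\sqrt q\|\Delta\|_F$.
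\end{lemma}

\begin{proof}
Rescale so that the norm is Euclidean, and work in $W$. Let $\Pi_\omega$ be the orthogonal projection onto $U_\omega$, and let $\bar\Pi=\E\Pi_\omega\succeq(1-q)I$. The map
\[
\mathcal T(V)=\E\big[\bar\Pi^{-1}(\Pi_\omega-\bar\Pi)V(\Pi_\omega-\bar\Pi)\bar\Pi^{-1}\big]
\]
is positive, and $\mathcal T(I)=\bar\Pi^{-1}-I$. Its norm on symmetric matrices is thus at most $q/(1-q)<1$. Solve $V+\mathcal T(V)=\bar\Pi^{-1}\Delta\bar\Pi^{-1}$ by a Neumann series, and take $\Delta_\omega=\Pi_\omega V\Pi_\omega$. This proves the first claim.

For the second, $\E\|V-\Delta_\omega\|_F\le2\E\|(I-\Pi_\omega)V\|_F\le2\sqrt q\|V\|_F$. Hence $\|V-\Delta\|_F\le2\sqrt q\|V\|_F$ and $\|V\|_F\le2\|\Delta\|_F$. The triangle inequality finishes the proof.
\end{proof}

\subsection{A single step}

\begin{lemma}\label{lem:single}
Let $a_t\le a\le a_t+d$ and $b_t-2d\le b\le b_t$, and let $\Delta$ be on $W(a,b)$. Then $\Delta=\sum_{i=1}^nE_i$, where $E_i$ is on $W(a,b)$, $X_iE_iX_i$ is on $W(a+1,b+1)$, and $\sum_i\|E_i\|_t\le C\|\Delta\|_t$. In particular, $\Delta+\partial E$ is on $W(a+1,b+1)$ and has norm at most $C\|\Delta\|_t$.

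If $t=T$ and $b=n-a$, the same holds with $b-1$ in place of $b+1$.
\end{lemma}

\begin{proof}
Let $U_i$ consist of the $v\in W(a,b)$ for which $X_iv$ lies in the target space. The additional conditions on $v$ are the following:
\begin{itemize}
\item $v(B)=0$ if $|B|\in\{a,a+1\}$ and $i\in B$;
\item in the second case only, $v(B)=0$ if $|B|\in\{b-1,b\}$ and $i\notin B$;
\item $\langle g_A,v\rangle=0$ for $A\in S_i=\{A:|A|_*\in\{a,a+1\},\ i\text{ inward for }A\}$.
\end{itemize}
A given $A$ or $B$ is constrained for at most a fraction $q=(a+1)/n\le(1-\gamma)/2$ of the indices $i$.

Write $v\in W(a,b)$ as $v'+v''$, where $v''$ lives on the levels $a,a+1,b-1,b$, and $v'$ lives on $R=\{a+2\le|B|\le b-2\}$. Those four levels have exponentially small $\nu_t$-mass, and $\nu_t(R)\ge1-e^{-cn}$. Let $v_i''$ be the part of $v''$ forbidden by the first two conditions.

To move $v$ into $U_i$, subtract $v_i''$. Then use (I2) on $R$ to cancel the inner products with $g_A$, for $A\in S_i$ and for $|A|_*<a$. By (I1), $v_i''$ contributes only $o(\|v\|_t)$ to the vector of these inner products. Hence
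\[
\dist_t(v,U_i)^2\le\|v_i''\|_t^2+\sum_{A\in S_i}\langle g_A,v\rangle^2+o(1)\|v\|_t^2 .
\]
Also by (I1), $\sum_{|A|_*\le a+1}\langle g_A,v\rangle^2\le\|v'\|_t^2+o(1)\|v\|_t^2$. Averaging over $i$ gives
\[
\E_i\dist_t(v,U_i)^2\le(q+o(1))\|v\|_t^2 .
\]
Apply Lemma \ref{lem:subspace} and take $E_i=\Delta_i/n$.
\end{proof}

\subsection{A long walk}

\begin{lemma}\label{lem:walk}
Let $\Delta$ be on $W'=W(a_t+d,b_t-d)$.

(a) Let $t<t'\le\min(T,t+\beta n)$. There are flows $E^{t+1},\dots,E^{t'}$ such that, for $t\le r\le t'$, the matrix $\Delta+\partial(E^{t+1}+\dots+E^r)$ is on $W_r$, and also on $W_{r+1}$ if $r<t'$. Its norm $\|\cdot\|_r$ and the costs $\cost_r(E^r)$ are at most $n^C\|\Delta\|_t$.

(b) Let $t=T$ and $Z\Delta Z=-\Delta$. There is a flow $E$ with $\cost_T(E)\le n^C\|\Delta\|_T$ such that $\Delta'=\Delta+\partial E$ is on $W'$ and
\[
\|\Delta'\|_{\rm op}\le(1+4n^{-2})\|\Delta\|_{\rm op},\qquad\|\Delta'\|_F\le\tfrac12\|\Delta\|_F .
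\]
\end{lemma}

\begin{proof}
\emph{The walk.} Let $\omega=(i_1,\dots,i_{n^2})$ be independent and uniform in $\{0,\dots,n\}$. Put $I_j=\varnothing+i_1+\dots+i_j$ and $X_{I_j}=X_{i_1}\cdots X_{i_j}$.

If the number $j$ of steps is replaced by a Poisson variable of mean $j$, then the coordinates flip independently with probability $(1-\lambda_j)/2$, where $\lambda_j=e^{-2j/(n+1)}$. This Poisson variable equals $j$ with probability at least $1/(3n)$. So the law of $I_j$ is at most $3n$ times the law with independent flips.

Put $c_j=n/2-\lambda_j(n/2-\mu_t)$. In case (a), let $j(r)$ be the least $j$ with $c_j\ge\mu_r-1$. Then $j(t)=0$ and $j(r)=O(n\log n)$. The increments of $c_j$ are at most one, so
\begin{equation}\label{eq:track}
\mu_r-2\le c_j\le\mu_r\qquad\text{for }j(r-1)\le j\le j(r).
\end{equation}
We define a list of \emph{checkpoints} $(j,a,b)$. In case (a), they are the triples $(j,a_r,b_r)$ with $t<r\le t'$ and $j(r-1)\le j\le j(r)$. In case (b), they are $(j,a_T,b_T)$ for $j<n^2$, together with $(n^2,a_T+d,b_T-d)$.

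Let $R_\omega$ consist of the $B$ with $a_t+d\le|B|\le b_t-d$ such that $a\le|B+I_j|\le b$ at every checkpoint. Let $S_\omega$ consist of the $A$ such that $|A|_*<a_t+d$, or $|A+I_j|_*<a$ at some checkpoint. Set
\[
U_\omega=\{v\in\R^{R_\omega}:\langle g_A,v\rangle=0\text{ for all }A\in S_\omega\}\subseteq W'.
\]
Then $X_{I_j}U_\omega\subseteq W(a,b)$ at every checkpoint. By \eqref{eq:ball}, $|S_\omega|\le e^{-cn}K_t$.

\emph{Most walks respect the constraints.} Under independent flips, $|B+I_j|$ has mean $c_j+\lambda_j(|B|-\mu_t)$. Suppose $a_t+d\le|B|\le b_t-d$. Then this mean lies in $[a+d-3,b-d+3]$ at every checkpoint. In case (a), this follows from \eqref{eq:track} and the monotonicity of $h_t$. In case (b), it follows from $c_j=n/2$ and $\lambda_{n^2}\le e^{-n}$. Similarly, if $|A|_*\ge a_t+d$, the mean of $|A+I_j|$ lies in $[a+d-3,n-a-d+3]$. For such $B$ and $A$, Hoeffding's inequality and a union bound give
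\[
\Prob(B\notin R_\omega)\le n^{-10},\qquad p(A):=\Prob(A\in S_\omega)\le n^{-10}.
\]
Set $p(A)=0$ for $|A|_*<a_t+d$.

Let $v\in W'$. Except with probability $Cn^{-10}$, we have $\nu_t(R_\omega)\ge1/2$. On that event, restrict $v$ to $R_\omega$ and correct it by (I2). Using (I1) for the deleted part, we obtain
\[
\E_\omega\dist_t(v,U_\omega)^2\le Cn^{-10}\|v\|_t^2+C\sum_Ap(A)\langle g_A,v\rangle^2 .
\]
List the sets $A$ in decreasing order of $p(A)$, and cut the list into blocks of size $K_t$. The maximum of $p$ on a block is at most its average on the preceding block. So the block maxima sum to at most $n^{-10}+\sum_Ap(A)/K_t\le2n^{-10}$. Apply (I1) to each block. We conclude that Lemma \ref{lem:subspace} applies with $q=n^{-2}$.

\emph{The flows.} Write $\Delta=\E\Delta_\omega$ accordingly, and define
\[
\Delta^{(j)}=\E\big[X_{I_j}\Delta_\omega X_{I_j}\big],\qquad E_i^{(j)}=\E\big[\one(i_j=i)X_{I_{j-1}}\Delta_\omega X_{I_{j-1}}\big].
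\]
Then $\Delta^{(j)}-\Delta^{(j-1)}=\partial E^{(j)}$.

In case (a), take $E^r=\sum_{j(r-1)<j\le j(r)}E^{(j)}$. The checkpoints give the required ranges. Comparison with independent flips bounds $\E[X_{I_j}\D_{\nu_t}X_{I_j}]$ by $3n$ times the diagonal matrix of the product Bernoulli$(c_j/n)$ law. By \eqref{eq:track}, this is at most $Cn\D_{\nu_r}$. Since $\pm\Delta_\omega\preceq2\|\Delta\|_t\D_{\nu_t}$, the bounds on norms follow. Lemma \ref{lem:flow}(a) gives the bounds on costs.

In case (b), take $E=\sum_{j\le n^2}E^{(j)}$. Since $\nu_T$ is uniform, the bounds on the cost and the operator norm follow from Lemmas \ref{lem:flow} and \ref{lem:subspace}. Now pass to the basis indexed by inputs $x$. There $\Delta$ has zero diagonal, because $Z\Delta Z=-\Delta$. Averaging $X_i\Delta X_i$ over $0\le i\le n$ multiplies its $(x,y)$ entry by $1-2|x+y|/(n+1)$. Therefore
\[
\|\Delta'\|_F\le\big\|\E X_{I_{n^2}}\Delta X_{I_{n^2}}\big\|_F+\E\|\Delta_\omega-\Delta\|_F\le\Big(\big(1-\tfrac2{n+1}\big)^{n^2}+\tfrac8n\Big)\|\Delta\|_F .\qedhere
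\]
\end{proof}

\subsection{Proof of Proposition \ref{prop:exact}}

We first carry $\Delta$ to time $T$. Starting with a matrix on $W_t$, $t<T$, perform the following cycle, and stop as soon as time $T$ is reached.
\begin{enumerate}
\item Advance to the first time $t_1$ with $h_{t_1}=h_t+2d$. At each time $r$ with $a_{r+1}=a_r+1$, apply Lemma \ref{lem:single} once. On arrival at time $r$, the matrix is then on $W(a_r,a_r+h_t)\subseteq W_r$. We have $t_1-t\le Cd$.
\item At time $t_1$, apply Lemma \ref{lem:single} another $d$ times. The matrix is now on $W(a_{t_1}+d,b_{t_1}-d)$.
\item Apply Lemma \ref{lem:walk}(a) to reach time $\min(T,t_1+\lfloor\beta n\rfloor)$.
\end{enumerate}
Each flow used at time $r$ satisfies the hypothesis of Lemma \ref{lem:flow}(a) at that time. Within one cycle, all norms and costs are at most $e^{Cd}$ times the initial norm. There are $O(1/\beta)$ cycles, so the total loss is $e^{Cd}$.

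At time $T$, apply the second part of Lemma \ref{lem:single} $d$ times. This gives a matrix $\widetilde\Delta$ on the $Z$-invariant space $W(a_T+d,b_T-d)$.

Call $(V-ZVZ)/2$ the \emph{odd part} of a matrix $V$. Taking the odd part increases neither the operator norm nor the Frobenius norm, and what is discarded commutes with $Z$. Let $V_0$ be the odd part of $\widetilde\Delta$. Given $V_k$, let $E^{[k]}$ be the flow from Lemma \ref{lem:walk}(b), and let $V_{k+1}$ be the odd part of $V_k+\partial E^{[k]}$. Then
\[
\|V_k\|_{\rm op}\le\min\big\{(1+4n^{-2})^k,\ 2^{n/2-k}\big\}\|V_0\|_{\rm op},
\]
so $\sum_k\|V_k\|_T\le Cn\|\widetilde\Delta\|_T$. The series $E=\sum_kE^{[k]}$ thus converges to a flow of cost at most $n^C\|\widetilde\Delta\|_T$. By telescoping, $\widetilde\Delta+\partial E$ is the sum of the discarded parts, and so commutes with $Z$.

Let $E^r$ be the sum of all flows used at time $r$. These flows have the stated properties. \qed

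\appendix

\section{Proof of Lemma \ref{lem:gram}}\label{app:gram}

Let $p=2n^5$, and let $\|\cdot\|_{S_p}$ be the Schatten norm. The quantity $\|Y^{\sT}Y-\Sigma\|_{S_p}^p$ is a polynomial of degree at most $2p\le n^6$ in the values of $f$. To estimate its expectation, we may therefore assume that all these values are independent.

We use the noncommutative Khintchine inequality \cite{LP,Pi}. For $p\ge2$, independent uniform signs $f(x)$, and matrices $V_x$,
\[
\Big(\E\Big\|\sum_xf(x)V_x\Big\|_{S_p}^p\Big)^{1/p}\le C\sqrt p\,\max\Big\{\Big\|\Big(\sum_xV_xV_x^{\sT}\Big)^{1/2}\Big\|_{S_p},\ \Big\|\Big(\sum_xV_x^{\sT}V_x\Big)^{1/2}\Big\|_{S_p}\Big\}.
\]
Define $U_D(B,j)=\one(B=A_j+D)u_j(B)$ and $Y_x=N^{-1/2}\sum_D\chi_D(x)U_D$. Then $Y=\sum_xf(x)Y_x$, and
\[
\sum_xY_x^{\sT}Y_x=\sum_DU_D^{\sT}U_D=\Sigma,\qquad\sum_xY_xY_x^{\sT}=\sum_DU_DU_D^{\sT}\preceq K\kappa I .
\]
Thus $Y^{\sT}Y-\Sigma=\sum_{x\ne y}f(x)f(y)Y_x^{\sT}Y_y$.

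We decouple in the standard way. The last sum is four times the average, over a uniform subset $J$ of inputs, of the terms with $x\in J$ and $y\notin J$. In these terms replace $f(y)$ by an independent copy $f'(y)$, and restore the missing terms by Jensen's inequality. It therefore suffices to bound $\sum_{x,y}f(x)f'(y)Y_x^{\sT}Y_y$.

Apply the Khintchine inequality twice, as in \cite{HP}. We get $Cp$ times the largest $S_p$ norm among four block matrices. They are the row of all $Y_x^{\sT}Y_y$, the column of all $Y_x^{\sT}Y_y$, and the square arrays $(Y_x^{\sT}Y_y)_{x,y}$ and $(Y_y^{\sT}Y_x)_{x,y}$. Their dimensions are at most $N^4$, so their $S_p$ norms are at most twice their operator norms.

The first two have operator norm at most $\sqrt{K\kappa\|\Sigma\|_{\rm op}}$, and the third at most $K\kappa$. The fourth is orthogonally equivalent to $(U_{D'}^{\sT}U_D)_{D,D'}$, whose entry in position $((D,j),(D',l))$ is
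\[
\one(A_j+D'=A_l+D)\,u_j(A_j+D')\,u_l(A_j+D').
\]
Each row and column has at most $K$ nonzero entries, each of size at most $\kappa$. So its norm is also at most $K\kappa$. Markov's inequality completes the proof. \qed

\section{Proof of Lemma \ref{lem:step}}\label{app:step}

\emph{The distributions $\sigma^i$.} Let $v=\mu_{t+1}-\mu_t=e^{-4m/\mu_{t+1}}$. Let $p_s(k)$ and $F_s(k)$ be the mass function and distribution function of $\mathrm{Bin}(n,s)$. Suppose $|k-\mu_t|\le m+1$ and $s\in[\tau_t,\tau_{t+1}]$. Concavity of $s\mapsto\log p_s(k)$ gives $p_s(k)\le e^{2(m+1)/\mu_t}p_{\tau_t}(k)$. Also $(n-k)/(n(1-s))\le e^{(m+2)/\mu_t}$. Hence
\begin{equation}\label{eq:flux}
F_{\tau_t}(k)-F_{\tau_{t+1}}(k)=\int_{\tau_t}^{\tau_{t+1}}p_s(k)\frac{n-k}{1-s}\,ds\le v\,e^{(3m+4)/\mu_t}p_{\tau_t}(k)\le p_{\tau_t}(k).
\end{equation}
If $k-\mu_t=o(n)$, the integral equals $(v+o(1))p_{\tau_t}(k)$.

Let $\widetilde F_t$ be the distribution function of $|B|$ under $\rho_t$. Since $a_t$ and $b_t$ have increments $0$ or $1$, inequality \eqref{eq:flux} gives
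\[
\widetilde F_t(k-1)\le\widetilde F_{t+1}(k)\le\widetilde F_t(k)\qquad\text{for all }k.
\]
So the following rule takes $\rho_t$ to $\rho_{t+1}$. At level $k$, add a uniformly chosen new element with probability
\[
u(k)=\frac{\widetilde F_t(k)-\widetilde F_{t+1}(k)}{\widetilde F_t(k)-\widetilde F_t(k-1)}\in[0,1],
\]
and otherwise do nothing.

Let $\pi_i\sigma^i(B)$ be the probability of starting at $B$ and adding $i$, where $i=0$ means doing nothing. Then $n\pi_1=v+o(1)$, so $\pi_0\ge c$ and $n\pi_1\ge c$. For $i\ge1$,
\[
\sigma^i(B)=\rho_t(B)\frac{u(|B|)\one(i\notin B)}{\pi_1(n-|B|)},\qquad\sigma^0(B)=\rho_t(B)\frac{1-u(|B|)}{\pi_0}.
\]
Thus $\sigma^i\le C\nu_t$ and $X_i\sigma^i\le C\nu_{t+1}$. Property (4) holds at time $t$ with $\varphi(0)=1/(1-\tau_t)$ and $\varphi(1)=0$. When $|B|-\mu_t=o(n)$, we have $\nu_{t+1}(B)/\nu_t(B)=1+o(1)$. So (4) holds for $X_i\sigma^i$ at time $t+1$, with $\varphi(0)=0$ and $\varphi(1)=1/\tau_{t+1}$.

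\emph{The functions $w^i$.} For $i\ge1$, set
\[
w^i(A)=\begin{cases}1,&|A|_*\ge a_{t+1}\text{ and }|A+i|_*\ge a_{t+1},\\[2pt]
\dfrac{w_t(A)}{\pi_1(n-a_t)},&|A|_*=a_t<a_{t+1}\text{ and }|A+i|_*=a_{t+1},\\[6pt]
0,&\text{otherwise}.\end{cases}
\]
Define $w^0$ by $\sum_{i\ge0}\pi_iw^i=w_t$. It is nonnegative, because $w_t\ge1\ge n\pi_1$ wherever $w_t\ne0$. All the $w^i$ are bounded, and they equal one for $|A|_*>a_{t+1}$.

The transfers in the first case are symmetric, so they cancel. Those in the second case occur only when $a_t$ advances, and they spread the entire mass of level $a_t$ uniformly over the next level. Hence $\sum_i\pi_iX_iw^i=w_{t+1}$. Properties (1)--(3) follow at both times. \qed

\end{document}
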